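\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\calL}{\mathcal L}
\newcommand{\calE}{\mathcal E}
\newcommand{\cl}{\overline}
\newcommand{\ddc}{dd^c}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Pluriregular subsets of non-pluripolar sets]{Pluriregular subsets of non-pluripolar sets in $\C^n$}
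\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Ancona's theorem in several complex variables: every compact set in $\C^n$ becomes locally pluriregular after the removal of an open set of arbitrarily small capacity. The remaining set can be required to contain any given compact set of locally pluriregular points. We deduce this from a theorem on measures. Every finite measure that vanishes on pluripolar sets has a restriction of almost full mass whose support is locally pluriregular, whose Monge--Amp\`ere potential is continuous, and which has the Bernstein--Markov property for all continuous weights. We also prove a H\"older version. A Borel set contains a compact set with H\"older continuous Green function, or equivalently a Markov set, if and only if it is charged by the Monge--Amp\`ere measure of a H\"older continuous plurisubharmonic function.
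\end{abstract}
\maketitle

\section{Introduction and main results}

We ask how much of a compact set in $\C^n$ must be discarded to make it locally pluriregular. This section states three answers: one in terms of capacity, one in terms of a given measure, and one with H\"older estimates.

For $\delta>0$, let $\calL_\delta$ be the class of plurisubharmonic functions $u$ on $\C^n$ with $u\le\delta\log^+\norm z+C_u$. For a compact set $K$ and a weight $\psi\in C(K)$, put
\[
 V_{\delta,K,\psi}=\sup\{u\in\calL_\delta:u\le\psi\text{ on }K\},
 \qquad V_K=V_{1,K,0}.
\]
The set $K$ is \emph{pluriregular} if the upper regularization $V_K^*$ vanishes on $K$. Its set of locally pluriregular points is
\[
 R(K)=\{a\in K:V_{K\cap\cl B(a,r)}^*(a)=0\text{ for every }r>0\},
\]
and $K$ is \emph{locally pluriregular} if $R(K)=K$. We allow $K$ to be empty in this definition. On a nonempty locally pluriregular set, every continuous weight has a continuous extremal function \cite{Siciak}.

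Global pluriregularity does not imply local pluriregularity, by an example of Sadullaev \cite{Sadullaev}. Narzillaev \cite{Narzillaev} showed that weighted regularity can be lost when $\delta$ increases, even on a pluriregular, polynomially convex set that is non-pluripolar and non-plurithin at each of its points. He also described $K\setminus R(K)$ through the plurifine topology.

The set $K\setminus R(K)$ is always pluripolar \cite{BT82}, so it lies in an open set of small capacity. Removing this open set, however, creates new irregular points, and repeating the removal need not lead to a regular set. In classical potential theory the difficulty was overcome by Ancona \cite{Ancona83,Ancona84}. He proved Choquet's conjecture that a compact set contains a regular compact subset whose complement in it has arbitrarily small capacity. For $n\ge2$ it has not been known, as far as we are aware, whether a non-pluripolar compact set must contain even one nonempty pluriregular compact set. Our first theorem gives the full analogue of Ancona's result.

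Throughout the paper, $\Omega\subset\C^n$ is a bounded strictly pseudoconvex domain with smooth boundary, for example a ball. We write $\Capa$ for the Bedford--Taylor capacity relative to $\Omega$.

\begin{theorem}\label{thm:main}
Let $K\subset\Omega$ be compact.
\begin{enumerate}
\item For every $\eps>0$, there is a locally pluriregular compact set $L\subset K$ such that
\[
 \Capa(K\setminus L)<\eps.
\]
\item A compact set $F\subset K$ is contained in a locally pluriregular compact subset of $K$ if and only if $F\subset R(K)$.
\end{enumerate}
\end{theorem}

In particular, $R(K)$ is the union of the locally pluriregular compact subsets of $K$. By capacitability, a Borel set is non-pluripolar exactly when it contains a nonempty locally pluriregular compact set. Moreover, a single increasing sequence of compact subsets of a non-pluripolar $K$ approximates all the functions $V^*_{\delta,K,\psi}$ by continuous extremal functions; see Corollary~\ref{cor:weighted}.

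We derive Theorem~\ref{thm:main} from a statement of Lusin type.

\begin{theorem}\label{thm:measure}
Let $\mu$ be a finite positive Borel measure on $\Omega$ that vanishes on pluripolar sets. For every Borel set $E\subset\Omega$ and every $\eps>0$, there is a compact set $L\subset E$ with $\mu(E\setminus L)<\eps$ and with the following properties.
\begin{enumerate}
\item If $\mu(N)=0$, then $L\setminus N$ is non-plurithin at every point of $L$. In particular, $L$ is locally pluriregular.
\item There is $u\in\PSH(\Omega)\cap C(\cl\Omega)$ with $(\ddc u)^n=\mu|_L$ and $u=0$ on $\partial\Omega$.
\end{enumerate}
\end{theorem}

Property (i) implies that $\mu|_L$ satisfies the Bernstein--Markov inequality on $L$ for every continuous weight; see Corollary~\ref{cor:BM}. This is the hypothesis under which Berman, Boucksom, and Witt Nystr\"om \cite{BBWN} prove convergence of Bergman measures. Property (ii) shows that $\mu$ is a countable sum of Monge--Amp\`ere measures of continuous plurisubharmonic functions, with disjoint compact supports. For bounded functions in place of continuous ones, this follows from the theorems of Cegrell \cite{Cegrell04} and Ko\l odziej \cite{Kol95}.

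The method is quantitative. Under a H\"older assumption on the measure, it gives H\"older estimates at every point and every scale.

\begin{theorem}\label{thm:holder}
Let $v$ be a H\"older continuous plurisubharmonic function on an open set $D\subset\C^n$. Let $\mu$ be a finite positive measure on $D$ that is absolutely continuous with respect to $(\ddc v)^n$. For every Borel set $E\subset D$ and every $\eps>0$, there are a compact set $L\subset E$ with $\mu(E\setminus L)<\eps$ and a constant $C$ such that
\begin{equation}\label{eq:local-holder}
 V_{L\cap\cl B(a,r)}^*(z)\le\frac{C}{r^3}\,\norm{z-a}^\alpha
 \qquad(a\in L,\ 0<r\le1,\ z\in\C^n).
\end{equation}
The exponent $\alpha>0$ depends only on $n$ and the H\"older exponent of $v$.
\end{theorem}

Local estimates of this form are related to the H\"older continuity of weighted extremal functions in the work of Nguyen \cite{Nguyen24} and Ahn \cite{Ahn}. Recall that a nonempty compact set $L$ is a \emph{Markov set} if, for some $C$ and $m$, every polynomial $p$ satisfies
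\[
 \sup_L\norm{\nabla p}\le C(\deg p)^m\sup_L|p|.
\]
Bia\l as-Cie\.z and Pierzcha\l a \cite{BCP} recently proved that this is equivalent to H\"older continuity of $V_L$. Together with their theorem, Theorem~\ref{thm:holder} determines which sets contain a Markov set.

\begin{corollary}\label{cor:markov}
For a Borel set $E\subset\C^n$, the following conditions are equivalent:
\begin{enumerate}
\item $E$ contains a nonempty compact set $L$ for which $V_L$ is H\"older continuous;
\item $E$ contains a Markov set;
\item $\int_{E\cap D}(\ddc v)^n>0$ for some H\"older continuous plurisubharmonic function $v$ on some open set $D$.
\end{enumerate}
They hold whenever $E$ has Hausdorff dimension greater than $2n-2$.
\end{corollary}

As in the classical case, the regular set in Theorem~\ref{thm:measure} is an intersection of approximately regular sets. The classical argument can use the fact that continuity of a potential passes to all smaller measures. For the Monge--Amp\`ere operator, that statement is the subject of Ko\l odziej's continuous subsolution problem \cite{DGZ}; it holds under a Dini condition \cite{KN}, which is not available here. We use two other arguments. First, we solve a penalized obstacle problem and repeatedly delete the set where the solution is far from the obstacle. Each deletion lowers a bounded energy, so the total deleted mass is small. Second, we show that an open set of small mass can be enlarged, keeping its mass small, until the potential of the measure on it is uniformly small on its complement. The first argument produces a Borel set, and the second replaces it by a compact one.

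Section~\ref{sec:prelim} lists the known results that we use. Section~\ref{sec:subsolution} contains the enlargement argument, and Section~\ref{sec:obstacle} treats the obstacle problem. Theorems~\ref{thm:main} and~\ref{thm:measure} are proved in Section~\ref{sec:regular}. Theorem~\ref{thm:holder} and Corollary~\ref{cor:markov} are proved in Section~\ref{sec:holder}.

\section{Preliminaries}\label{sec:prelim}

This section fixes notation and states the results on which the proofs depend. Facts given without a reference can be found in \cite{BT82,GZ,Klimek,Kol05}.

Write $\Omega=\{\rho<0\}$, where $\rho$ is a smooth defining function on a neighborhood of $\cl\Omega$ and $\rho-\norm z^2$ is plurisubharmonic. Measures are positive Borel measures, unless they are called signed. We abbreviate ``outside a pluripolar set'' to q.e. The letter $C$ denotes constants that may change from line to line. If $u$ is plurisubharmonic, then $u_s$ is its convolution with a standard radial kernel supported in $B(0,s)$, so $u_s\downarrow u$ as $s\downarrow0$.

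\subsection{Thinness and local regularity}

Negligible sets are pluripolar. For a non-pluripolar compact set $K$ and $\psi\in C(K)$, it follows that
\begin{equation}\label{eq:qe}
 V^*_{\delta,K,\psi}\text{ is the largest }u\in\calL_\delta
 \text{ with }u\le\psi\text{ q.e. on }K;
\end{equation}
see, for instance, the proof of \cite[Theorem~3.3]{Narzillaev}. If $K$ is pluripolar, then $V_K^*\equiv+\infty$. The set $K\setminus R(K)$ is pluripolar, because it is covered by the sets $K\cap B\cap\{V^*_{K\cap\cl B}>0\}$, where $B$ runs through the rational balls.

A set $E$ is non-plurithin at $a$ if $a$ is an accumulation point of $E$ and
\[
 \limsup_{E\setminus\{a\}\ni z\to a}w(z)=w(a)
\]
for every plurisubharmonic function $w$ near $a$. For a compact set $K$ and $a\in K$, we have the well-known criterion
\begin{equation}\label{eq:criterion}
 a\in R(K)\iff K\setminus P\text{ is non-plurithin at }a
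 \text{ for every pluripolar set }P;
\end{equation}
compare \cite[Section~5]{Narzillaev}. Indeed, if the right side holds, then $K\cap\cl B(a,r)$ is non-pluripolar, and we may test with its regularized extremal function. Conversely, let $a\in R(K)$, let $w$ be plurisubharmonic near $\cl B(a,r)$, and suppose that $w\le0$ q.e. on $K\cap B(a,r)$. For small $c>0$, the function $\max\{cw,\log(2\norm{z-a}/r)\}$ extends by its second entry to a member of $\calL_1$. It is nonpositive q.e. on $K\cap\cl B(a,r/2)$, so \eqref{eq:qe} gives $w(a)\le0$.

We use Hartogs' lemma in the following form. If plurisubharmonic functions $w_j$ converge in $L^1_{\mathrm{loc}}$ to a plurisubharmonic function $w$, if $L$ is compact, and if $q\in C(L)$, then
\begin{equation}\label{eq:hartogs}
 \limsup_{j\to\infty}\,\sup_L(w_j-q)\le\sup_L(w-q).
\end{equation}

\subsection{Capacity and energy}

For a Borel set $E\subset\Omega$,
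\[
 \Capa(E)=\sup\left\{\int_E(\ddc u)^n:u\in\PSH(\Omega),\ -1\le u\le0\right\}.
\]
Every pluripolar subset of $\Omega$ lies in open sets of arbitrarily small capacity. Mixed Monge--Amp\`ere measures of bounded plurisubharmonic functions on $\Omega$ are bounded by $C\Capa$, where $C$ depends only on $n$ and the bounds. These measures are local in the plurifine topology \cite{BT87}. We also use Demailly's inequality
\begin{equation}\label{eq:max}
 (\ddc\max\{u,w\})^n\ge\mathbf 1_{\{u\ge w\}}(\ddc u)^n
\end{equation}
for bounded plurisubharmonic $u$ and $w$, and the volume estimate
\begin{equation}\label{eq:volume}
 \vol(E)\le C\Capa(E)^2.
\end{equation}

Let $\calE_0$ be the class of bounded plurisubharmonic functions on $\Omega$ that tend to zero at $\partial\Omega$ and have finite Monge--Amp\`ere mass. We include the zero function. If $E\subset\Omega$ is compact, its regularized relative extremal function $h_E^*$ belongs to $\calE_0$, takes values in $[-1,0]$, equals $-1$ q.e. on $E$, and has Monge--Amp\`ere mass $\Capa(E)$.

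The comparison principle has two standard consequences. The first is the domination principle: if $u\in\calE_0$ and $w\le0$ is plurisubharmonic on $\Omega$, then
\begin{equation}\label{eq:domination}
 w\le u\quad(\ddc u)^n\text{-a.e.}
 \quad\Longrightarrow\quad w\le u\text{ on }\Omega.
\end{equation}
The second is that, for $u,w\in\calE_0$, $x\ge0$, and $y>0$,
\begin{equation}\label{eq:sublevel}
 y^n\Capa(\{w-u>x+y\})\le\int_{\{w-u>x\}}(\ddc u)^n.
\end{equation}

The energy of $u\in\calE_0$ is
\[
 I(u)=\frac1{n+1}\int_\Omega(-u)(\ddc u)^n.
\]
The energy estimate \cite[Theorem~3.2]{Cegrell98} with exponent one, followed by Young's inequality, gives $\int(-w)(\ddc u)^n\le I(w)+nI(u)$. Equivalently,
\begin{equation}\label{eq:convex}
 I(w)-I(u)\ge\int_\Omega(u-w)(\ddc u)^n\qquad(u,w\in\calE_0).
\end{equation}

\subsection{The Dirichlet problem}

By Cegrell's decomposition theorem \cite[Theorem~5.11]{Cegrell04}, a finite measure on $\Omega$ that vanishes on pluripolar sets has the form $f(\ddc\phi)^n$, with $\phi\in\calE_0$ and $f\ge0$ integrable.

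Suppose that $\sigma\le(\ddc v)^n$ for some $v\in\calE_0$. By Ko\l odziej's subsolution theorem \cite{Kol95}, there is a unique function
\[
 U[\sigma]\in\calE_0\qquad\text{with}\qquad(\ddc U[\sigma])^n=\sigma.
\]
More generally, let $H:\R\times\Omega\to[0,\infty)$ be bounded, continuous, and nondecreasing in the first variable. Then the equation
\begin{equation}\label{eq:semilinear}
 (\ddc u)^n=H(u,z)\,\sigma
\end{equation}
has a solution $u\in\calE_0$; see \cite{Kol00,CK}.

By the comparison principle, $U[\sigma]$ decreases when $\sigma$ increases, and $U[\sigma+\sigma']\ge U[\sigma]+U[\sigma']$. Hence, for every Borel set $A$,
\begin{equation}\label{eq:split}
 U[\sigma]\le U[\sigma|_A]\le U[\sigma]-U[\sigma|_{\Omega\setminus A}].
\end{equation}
Also, \eqref{eq:sublevel} gives
\begin{equation}\label{eq:weak}
 \Capa(\{U[\sigma]<-t\})\le t^{-n}\sigma(\Omega)\qquad(t>0).
\end{equation}
Combining this with \eqref{eq:volume}, we obtain
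\begin{equation}\label{eq:L1}
 \sigma_j\le\sigma,\quad\sigma_j(\Omega)\to0
 \quad\Longrightarrow\quad U[\sigma_j]\to0\text{ in }L^1(\Omega).
\end{equation}

\section{Measures with a continuous subsolution}\label{sec:subsolution}

We first reduce to measures dominated by the Monge--Amp\`ere measure of a continuous function. Such a measure is much smaller than capacity on small sets. We use this to restrict it to a compact set with pointwise control of the potential.

Call a measure $\nu$ \emph{admissible} if it has compact support in $\Omega$ and $\nu\le(\ddc v)^n$ for a continuous plurisubharmonic function $v$ on a neighborhood of $\cl\Omega$. We call $v$ a subsolution for $\nu$. Every measure bounded by a multiple of $\nu$ is again admissible. If $c>\max_{\cl\Omega}v$ and $b$ is large, then $\max\{v-c,b\rho\}$ belongs to $\calE_0$ and equals $v-c$ near $\supp\nu$. Thus $U[\sigma]$ is defined for all $\sigma\le\nu$, and
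\begin{equation}\label{eq:barrier}
 b\rho\le U[\sigma]\le0.
\end{equation}
In particular, extending $U[\sigma]$ by $b\rho$ gives a plurisubharmonic function on a neighborhood of $\cl\Omega$.

\begin{lemma}\label{lem:reduction}
Let $\mu$, $E$, and $\eps$ be as in Theorem~\ref{thm:measure}. There is a compact set $K\subset E$ such that $\mu(E\setminus K)<\eps$ and $\mu|_K$ is admissible.
\end{lemma}

\begin{proof}
Write $\mu=f(\ddc\phi)^n$ with $\phi\in\calE_0$. Choose $N$ and a compact set $K_0\subset E\cap\{f\le N^n\}$ with $\mu(E\setminus K_0)<\eps/2$. For large $b$, the function $u=\max\{N\phi-1,b\rho\}$ equals $N\phi-1$ near $K_0$ and extends by $b\rho$ across $\partial\Omega$. Thus $\mu|_{K_0}\le(\ddc u)^n$.

Choose $s_j\downarrow0$ so fast that $\mu(\{u_{s_j}>u+1/j\})<2^{-j-1}\eps$ for $j\ge1$. Put
\[
 v=\sup_{j\ge1}\,(u_{s_j}-1/j),\qquad
 K=K_0\cap\bigcap_{j\ge1}\{u_{s_j}\le u+1/j\}.
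\]
The set $K$ is compact because $u$ is upper semicontinuous, and $\mu(E\setminus K)<\eps$. Since $u_{s_j}\le u_{s_k}$ for $j\ge k$, the maximum of the first $k$ terms differs from $v$ by at most $1/k$. Hence $v$ is continuous and plurisubharmonic near $\cl\Omega$. Finally, $v\ge u$, with equality on $K$. By \eqref{eq:max},
\[
 (\ddc v)^n\ge\mathbf 1_K(\ddc u)^n\ge\mu|_K.\qedhere
\]
\end{proof}

The next estimate is obtained by smoothing the subsolution and integrating by parts. This device is familiar for H\"older continuous potentials; see \cite{DNS,Nguyen20}.

\begin{lemma}\label{lem:capacity}
Let $\nu$ be admissible, and let $\varpi$ be a modulus of continuity of a subsolution $v$ near $\cl\Omega$. There are $C,s_0>0$ such that
\begin{equation}\label{eq:capacity}
 \nu(E)\le C\bigl(\varpi(s)\Capa(E)+s^{-2n}\Capa(E)^2\bigr)
\end{equation}
for all Borel sets $E\subset\Omega$ and $0<s<s_0$. In particular, $\nu(E)=o(\Capa(E))$ uniformly as $\Capa(E)\to0$.
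\end{lemma}

\begin{proof}
On $\Omega$ we have $|v_s-v|\le\varpi(s)$, and the density of $(\ddc v_s)^n$ is at most $Cs^{-2n}$. Put
\[
 T_s=\sum_{i=0}^{n-1}(\ddc v)^i\wedge(\ddc v_s)^{n-1-i}.
\]
Let $\varphi\ge0$ be a difference of bounded plurisubharmonic functions on $\Omega$, and suppose that $\varphi$ has compact support. Since $(\ddc v)^n-(\ddc v_s)^n=\ddc(v-v_s)\wedge T_s$, integration by parts gives
\begin{equation}\label{eq:parts}
 \begin{aligned}
 \int\varphi\,d\nu
 &\le\int\varphi\,(\ddc v_s)^n+\int(v-v_s)\,\ddc\varphi\wedge T_s\\
 &\le Cs^{-2n}\norm\varphi_{L^1(\Omega)}
   +\varpi(s)\,|\ddc\varphi\wedge T_s|(\Omega).
 \end{aligned}
\end{equation}
The last factor is the total variation of a signed measure.

By inner regularity, it suffices to prove \eqref{eq:capacity} for compact $E$. Put
\[
 h=h_E^*,\qquad\varphi=\max\{h,-1/2\}-h,\qquad S=\{h\le-1/2\}.
\]
Then $S\Subset\Omega$, $0\le\varphi\le\mathbf 1_S$, and $\varphi=1/2$ q.e. on $E$. By \eqref{eq:weak}, $\Capa(S)\le3^n\Capa(E)$. Hence \eqref{eq:volume} gives $\norm\varphi_{L^1}\le C\Capa(E)^2$.

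The functions $h$ and $\max\{h,-1/2\}$ agree on the plurifine open set $\Omega\setminus S$, so $\ddc\varphi\wedge T_s$ is carried by $S$. It is a difference of sums of mixed Monge--Amp\`ere measures of uniformly bounded functions. Its total variation is therefore at most $C\Capa(S)$. Now \eqref{eq:parts} gives \eqref{eq:capacity}. For the last assertion, first choose $s$ small and then let $\Capa(E)\to0$.
\end{proof}

A measure of small mass can have a potential that is far from zero at some points. The next lemma removes those points as well, and shows that this process does not consume much mass.

\begin{lemma}\label{lem:compact}
Let $\nu$ be admissible, and let $t,\eps>0$. There is $\eta>0$ with the following property. If $\sigma\le\nu$ and $A\subset\Omega$ is a Borel set with $\sigma(\Omega\setminus A)<\eta$, then there is a compact set $L\subset A$ such that
\[
 \nu(A\setminus L)<\eps,\qquad
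 U[\sigma|_L]\le U[\sigma]+t\quad\text{at every point of }L.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:capacity}, we can choose $0<\eta<\eps/4$ so that
\begin{equation}\label{eq:half}
 \Capa(E)\le4\eta t^{-n}\quad\Longrightarrow\quad
 \nu(E)\le\tfrac12t^n\Capa(E)\le2\eta.
\end{equation}
Put $\lambda=\nu|_A+\sigma|_{\Omega\setminus A}$, so that $\sigma\le\lambda\le\nu$. Choose a compact set $A_0\subset A$ with $\nu(A\setminus A_0)<\eta$. Define
\[
 O_0=\Omega\setminus A_0,\qquad
 O_{i+1}=O_0\cup\{U[\lambda|_{O_i}]<-t\}.
\]
These sets are open by upper semicontinuity, and they increase by induction. We have $\lambda(O_0)<2\eta$. If $\lambda(O_i)\le4\eta$, then \eqref{eq:weak} and \eqref{eq:half} give
\[
 \lambda(O_{i+1})\le\lambda(O_0)+\nu(\{U[\lambda|_{O_i}]<-t\})\le4\eta.
\]
Thus $O=\bigcup_iO_i$ satisfies $\lambda(O)\le4\eta$. The set $L=\Omega\setminus O=A_0\setminus O$ is compact, and $\nu(A\setminus L)\le\lambda(O)<\eps$.

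The functions $U[\lambda|_{O_i}]$ decrease and are bounded below by $U[\nu]$. By the Bedford--Taylor convergence theorem and uniqueness, their pointwise limit is $U[\lambda|_O]$. Each of them is at least $-t$ on $L$. Therefore
\[
 U[\sigma|_O]\ge U[\lambda|_O]\ge-t\quad\text{on }L,
\]
and \eqref{eq:split} completes the proof.
\end{proof}

A strict upper bound on a compact set survives a further restriction, provided that the mass removed is small enough.

\begin{lemma}\label{lem:stable}
Let $\sigma$ be admissible, let $L\subset\Omega$ be compact, and let $q\in C(L)$ satisfy $U[\sigma|_L]<q$ on $L$. There is $\theta>0$ such that $U[\sigma|_{L'}]<q$ on $L$ for every Borel set $L'\subset L$ with $\sigma(L\setminus L')<\theta$.
\end{lemma}

\begin{proof}
Suppose that $L_j\subset L$ and $\sigma(L\setminus L_j)\to0$. By \eqref{eq:split} and \eqref{eq:L1}, $U[\sigma|_{L_j}]\to U[\sigma|_L]$ in $L^1(\Omega)$. The upper semicontinuous function $U[\sigma|_L]-q$ has a negative maximum on $L$. Hence \eqref{eq:hartogs} gives $U[\sigma|_{L_j}]<q$ on $L$ for all large $j$.
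\end{proof}

\section{A penalized obstacle problem}\label{sec:obstacle}

We now construct a Borel set of almost full measure on which potentials of measures with bounded density stay uniformly close to $\rho$. We then explain why this one weight controls local regularity.

Approximating an envelope by solutions of equations such as \eqref{eq:semilinear} is a known method; see Berman \cite{Berman} and Guedj, Lu, and Zeriahi \cite{GLZ}. Here we also change the set that carries the measure, and we keep track of the minimal energy as that set shrinks.

\begin{proposition}\label{prop:obstacle}
Let $\nu$ be admissible, and let $(t_k,M_k)$ be a finite or infinite sequence of pairs of positive numbers. There is a Borel set $A\subset\supp\nu$ with
\begin{equation}\label{eq:loss}
 \nu(\Omega\setminus A)\le2I(\rho)\sum_k\frac1{M_kt_k}
\end{equation}
and with the following property. For every $k$ and every $\eta>0$, there is a measure $\sigma\le M_k\nu$ such that
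\begin{equation}\label{eq:obstacle}
 \sigma(\Omega\setminus A)<\eta,\qquad
 U[\sigma]\ge\rho\ \text{ on }\Omega,\qquad
 U[\sigma]\le\rho+t_k\ \text{ on }A.
\end{equation}
\end{proposition}

\begin{proof}
Put $g(x)=\min\{\max\{x,0\},1\}$ and $G(x)=\int_0^xg(y)\,dy$. The function $G$ is convex and nonnegative. It vanishes for $x\le0$ and is at least $1/2$ for $x\ge1$. For a Borel set $B\subset\Omega$, define
\[
 J_{k,B}(w)=I(w)+M_kt_k\int_BG\Bigl(\frac{w-\rho}{t_k}\Bigr)\,d\nu,
 \qquad\Phi_k(B)=\inf_{w\in\calE_0}J_{k,B}(w).
\]
Then $\Phi_k$ is nondecreasing in $B$. Testing with $w=\rho$ shows that $0\le\Phi_k\le I(\rho)$.

By \eqref{eq:semilinear}, there is $u=u_{k,B}\in\calE_0$ with
\begin{equation}\label{eq:penalized}
 (\ddc u)^n=M_k\,g\Bigl(\frac{u-\rho}{t_k}\Bigr)\,\nu|_B.
\end{equation}
This measure is carried by $\{u>\rho\}$, so $u\ge\rho$ on $\Omega$ by \eqref{eq:domination}. The function $u$ minimizes $J_{k,B}$. Indeed, \eqref{eq:convex} and the convexity of $G$ give, for $w\in\calE_0$,
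\[
 J_{k,B}(w)-J_{k,B}(u)
 \ge\int(u-w)(\ddc u)^n
 +M_k\int_B(w-u)\,g\Bigl(\frac{u-\rho}{t_k}\Bigr)\,d\nu=0.
\]
Put $B'=B\cap\{u\le\rho+t_k\}$. Using $u$ as a competitor for $B'$, we obtain
\begin{equation}\label{eq:drop}
 \Phi_k(B')\le J_{k,B'}(u)\le\Phi_k(B)-\tfrac12M_kt_k\,\nu(B\setminus B').
\end{equation}

Choose a sequence $k(0),k(1),\ldots$ in which every index occurs infinitely often. Set
\[
 A_0=\supp\nu,\qquad
 A_{i+1}=A_i\cap\{u_{k(i),A_i}\le\rho+t_{k(i)}\},\qquad
 A=\bigcap_iA_i.
\]
For fixed $k$, the sequence $\Phi_k(A_i)$ is nonincreasing and lies in $[0,I(\rho)]$. Hence \eqref{eq:drop} gives
\[
 \sum_{i:\,k(i)=k}\nu(A_i\setminus A_{i+1})
 \le\frac2{M_kt_k}\sum_{i\ge0}\bigl(\Phi_k(A_i)-\Phi_k(A_{i+1})\bigr)
 \le\frac{2I(\rho)}{M_kt_k}.
\]
Summing over $k$ proves \eqref{eq:loss}.

Given $k$ and $\eta$, choose $i$ with $k(i)=k$ and $M_k\nu(A_i\setminus A)<\eta$. Let $\sigma=(\ddc u_{k,A_i})^n$. Then $\sigma\le M_k\nu|_{A_i}$ by \eqref{eq:penalized}, and $U[\sigma]=u_{k,A_i}$. Since $A\subset A_{i+1}$, all three assertions in \eqref{eq:obstacle} hold.
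\end{proof}

For an admissible measure $\nu$ and a Borel set $B\subset\Omega$, consider the envelope with an almost everywhere constraint, as in \cite{GLZ}:
\[
 Q_B=\sup\{w\in\PSH(\Omega):w\le0\text{ on }\Omega,\ w\le\rho\ \nu\text{-a.e. on }B\}.
\]
We have $\rho\le Q_B\le0$, and $Q_B$ decreases when $B$ increases. The measures in Proposition~\ref{prop:obstacle} give upper bounds for this envelope:
\begin{equation}\label{eq:Q}
 \sigma\le M\nu,\quad U[\sigma]\ge\rho
 \quad\Longrightarrow\quad Q_B\le U[\sigma|_B]\text{ on }\Omega.
\end{equation}
To see this, note that every competitor $w$ satisfies $w\le\rho\le U[\sigma]\le U[\sigma|_B]$ almost everywhere for $\sigma|_B$, and apply \eqref{eq:domination}.

Since $\rho$ is strictly plurisubharmonic, bounds for $Q_B$ can be localized. This principle is due to Sadullaev \cite[Theorem~2.4]{Sadullaev}. We use the gluing from the proof of \cite[Theorem~4.2]{Narzillaev}.

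\begin{lemma}\label{lem:glue}
Let $\cl B(a,r)\subset\Omega$, and let $w\le1$ be plurisubharmonic on $B(a,r)$. There is a plurisubharmonic function $W\le0$ on $\Omega$ that equals $\rho$ outside $\{z\in B(a,r):w(z)>0\}$ and satisfies
\[
 r^2w(z)\le W(z)-\rho(z)+\norm{z-a}^2\qquad(z\in B(a,r)).
\]
Consequently, if $L\subset\Omega$ is compact, $Q_L(a)=\rho(a)$, and $\nu(N)=0$, then $L\setminus N$ is non-plurithin at $a$.
\end{lemma}

\begin{proof}
The function $\rho-\norm{z-a}^2+r^2w$ is plurisubharmonic on $B(a,r)$, and its boundary upper limits are at most $\rho$. Let $W$ be its maximum with $\rho$ in the ball, and let $W=\rho$ elsewhere. Then $W$ is plurisubharmonic, and $W\le0$ by the maximum principle. The other two properties follow from the definition.

Suppose that $L\setminus N$ is plurithin at $a$. After adding a constant and multiplying by a positive number, we find a small ball $B(a,r)$ and a plurisubharmonic function $w\le1$ on it such that $w(a)>0$ and $w\le0$ on $B(a,r)\cap L\setminus(N\cup\{a\})$. If $a$ is not an accumulation point of $L\setminus N$, we take $w=1$. Since $\nu(N\cup\{a\})=0$, the function $W$ is a competitor for $Q_L$. Thus $Q_L(a)\ge\rho(a)+r^2w(a)>\rho(a)$.
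\end{proof}

\section{Locally pluriregular subsets}\label{sec:regular}

We combine the two preceding sections to prove Theorem~\ref{thm:measure}. We then apply that theorem to weighted equilibrium measures to obtain Theorem~\ref{thm:main}, and we record two consequences for continuous weights.

\subsection{Subsets of large measure}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
By Lemma~\ref{lem:reduction}, there is a compact set $L_0\subset E$ such that $\mu(E\setminus L_0)<\eps/2$ and $\nu=\mu|_{L_0}$ is admissible.

Call a property of compact sets \emph{attainable} if the following holds. For every compact $K\subset\Omega$ and every $\eps'>0$, there are a compact set $L\subset K$ and $\theta>0$ such that $\nu(K\setminus L)<\eps'$ and every compact $L'\subset L$ with $\nu(L\setminus L')<\theta$ has the property. For $t>0$, we show that these two properties of $L'$ are attainable:
\begin{itemize}
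\item[$(R_t)$] $Q_{L'}\le\rho+3t$ on $L'$;
\item[$(C_t)$] there is $q\in C(L')$ with $|U[\nu|_{L'}]-q|\le2t$ on $L'$.
\end{itemize}

\emph{The property $(R_t)$.}
Apply Proposition~\ref{prop:obstacle} to $\nu|_K$ and a single pair $(t,M)$. If $M\ge1$ is large, the resulting set $A\subset K$ satisfies $\nu(K\setminus A)<\eps'/2$. Let $\eta$ be given by Lemma~\ref{lem:compact} for $M\nu$, $t$, and $\eps'/2$. For this $\eta$, take $\sigma\le M\nu$ as in \eqref{eq:obstacle}. Lemma~\ref{lem:compact} gives a compact set $L\subset A$ with $\nu(K\setminus L)<\eps'$ and
\[
 U[\sigma|_L]\le U[\sigma]+t\le\rho+2t\quad\text{on }L.
\]
If $\nu(L\setminus L')$ is small enough, then $U[\sigma|_{L'}]<\rho+3t$ on $L$ by Lemma~\ref{lem:stable}. Now \eqref{eq:Q} gives $(R_t)$.

\emph{The property $(C_t)$.}
Put $\sigma=\nu|_K$ and $q=U[\sigma]$. Let $\eta$ be given by Lemma~\ref{lem:compact} for $\nu$, $t$, and $\eps'/2$. By Lusin's theorem, there is a compact set $A\subset K$ such that $q|_A$ is continuous and $\nu(K\setminus A)<\min\{\eta,\eps'/2\}$. Lemma~\ref{lem:compact} gives a compact set $L\subset A$ with $\nu(K\setminus L)<\eps'$ and $U[\nu|_L]\le q+t$ on $L$. If $\nu(L\setminus L')$ is small enough, then \eqref{eq:split} and Lemma~\ref{lem:stable} give
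\[
 q\le U[\nu|_{L'}]<q+2t\quad\text{on }L.
\]
This is $(C_t)$.

\emph{The intersection.}
Arrange the properties $(R_{1/m})$ and $(C_{1/m})$, $m\ge1$, in one sequence. For $j\ge1$, apply the attainability of the $j$th property to $L_{j-1}$. We obtain a compact set $L_j\subset L_{j-1}$ and a number $\theta_j>0$, where
\[
 \nu(L_{j-1}\setminus L_j)<2^{-j-1}\min\{\eps,\theta_1,\ldots,\theta_{j-1}\}.
\]
The compact set $L=\bigcap_jL_j$ satisfies $\mu(E\setminus L)<\eps$, and $\nu(L_j\setminus L)<\theta_j$ for every $j\ge1$. Thus $L$ has all the properties in the sequence.

It follows that $Q_L=\rho$ on $L$. Since $\nu\le\mu$, Lemma~\ref{lem:glue} proves the first assertion of (i). Pluripolar sets are $\mu$-null, so $L$ is locally pluriregular by \eqref{eq:criterion}.

It also follows that $u=U[\nu|_L]=U[\mu|_L]$ has a continuous restriction to $L$. Extend $u$ by $b\rho$, with $b$ as in \eqref{eq:barrier}, and fix $t>0$. By Dini's theorem, $u_s\le u+t$ on $L\cup\partial\Omega$ for small $s$. The maximum principle gives $u_s-t\le0$ on $\Omega$. Since $(\ddc u)^n$ is carried by $L$, \eqref{eq:domination} gives
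\[
 u_s-t\le u\le u_s\quad\text{on }\cl\Omega.
\]
Hence $u$ is a uniform limit of continuous functions, which proves (ii).
\end{proof}

\subsection{Subsets of large capacity}

For a compact set $X\subset\Omega$, put
\[
 P_X=\sup\{w\in\PSH(\Omega):w\le0\text{ on }\Omega,\ w\le\rho\text{ q.e. on }X\}.
\]
By Choquet's lemma and negligibility, $P_X^*$ is itself a competitor. Thus $P_X$ is plurisubharmonic, $\rho\le P_X\le0$, and $P_X=\rho$ q.e. on $X$. The usual balayage argument shows that $(\ddc P_X)^n$ is supported on $X$. In particular, $P_X\in\calE_0$. For $a\in X$,
\begin{equation}\label{eq:P}
 a\in R(X)\iff P_X(a)=\rho(a).
\end{equation}
The forward implication follows from \eqref{eq:criterion} and the continuity of $\rho$. For the converse, suppose that $X\setminus N$ is plurithin at $a$ for a pluripolar set $N$. The function $W$ in the second part of the proof of Lemma~\ref{lem:glue} is then a competitor for $P_X$, and $W(a)>\rho(a)$.

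\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with (ii). If $X\subset Y$ are compact, then $R(X)\subset R(Y)$. This proves necessity. It also shows that a finite union of locally pluriregular compact sets is locally pluriregular.

Let $F\subset R(K)$ be compact and nonempty. For $m\ge1$, put
\[
 K_m=\{z\in K:\dist(z,F)\le1/m\},\qquad\mu_m=(\ddc P_{K_m})^n.
\]
The sets $K$ and $K_m$ agree near each point of $F$. Hence $F\subset R(K_m)$, and $P_{K_m}=\rho$ on $F$ by \eqref{eq:P}.

Fix $m$. Applying Theorem~\ref{thm:measure} to $\mu_m$ and taking finite unions, we find an increasing sequence of locally pluriregular compact sets $X_j\subset K_m$ whose union carries $\mu_m$. The functions $P_{X_j}$ decrease to a plurisubharmonic function $w$ with $\rho\le w\le0$. On $\bigcup_jX_j$ we have $w=\rho\le P_{K_m}$. By \eqref{eq:domination}, $w\le P_{K_m}$ on $\Omega$, and therefore $w=\rho$ on $F$.

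The open sets $\{P_{X_j}<\rho+1/m\}$ thus increase and cover $F$. By compactness, one of them contains $F$. We have found a locally pluriregular compact set $Y_m\subset K_m$ with
\[
 P_{Y_m}<\rho+1/m\quad\text{on }F.
\]

Now put
\[
 L=F\cup\bigcup_{m\ge1}Y_m\subset K.
\]
This set is compact, because $Y_m$ lies within distance $1/m$ of $F$. Each $Y_m=R(Y_m)$ is contained in $R(L)$. On $F$ we have $\rho\le P_L\le P_{Y_m}<\rho+1/m$ for every $m$, so $F\subset R(L)$ by \eqref{eq:P}. Hence $L$ is locally pluriregular, and (ii) is proved.

For (i), choose an open set $O\subset\Omega$ that contains the pluripolar set $K\setminus R(K)$ and satisfies $\Capa(O)<\eps$. Apply (ii) to $F=K\setminus O$.
\end{proof}

By \eqref{eq:criterion}, local pluriregularity is invariant under biholomorphic maps. Covering $F$ by finitely many coordinate balls shows that Theorem~\ref{thm:main}(ii) holds for compact subsets of any complex manifold.

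\subsection{Continuous weights}

The following two consequences follow from our theorems by standard arguments; compare \cite{Siciak,BBWN}. We include the short proofs.

\begin{corollary}\label{cor:weighted}
Let $K\subset\C^n$ be compact and non-pluripolar. There are locally pluriregular compact sets $L_1\subset L_2\subset\cdots\subset K$ such that $K\setminus\bigcup_jL_j$ is pluripolar. For every $\psi\in C(K)$ and every $\delta>0$, the functions $V_{\delta,L_j,\psi}$ are continuous and decrease to $V^*_{\delta,K,\psi}$ at every point of $\C^n$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} in a ball containing $K$, with $\eps=2^{-j}\Capa(K)$, and take finite unions. The sets $L_j$ so obtained are nonempty, and $K\setminus\bigcup_jL_j$ is a Borel set of capacity zero, hence pluripolar.

Let $V=V^*_{\delta,L_j,\psi}$. Then $V\le\psi$ q.e. on $L_j$, and hence everywhere on $L_j$ by \eqref{eq:criterion}. Thus $V=V_{\delta,L_j,\psi}$. Given $t>0$, compactness gives $V_s\le\psi+t$ on $L_j$ for small $s$. Since $V_s\in\calL_\delta$, we get $V_s-t\le V\le V_s$. Therefore $V$ is continuous.

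The decreasing limit in $j$ is at least $V^*_{\delta,K,\psi}$, belongs to $\calL_\delta$, and is at most $\psi$ q.e. on $K$. It equals $V^*_{\delta,K,\psi}$ by \eqref{eq:qe}.
\end{proof}

In particular, $V^*_{\delta,L_j,\psi}=V_{\delta,L_j,\psi}$ for all $\delta$. The loss of weighted regularity found in \cite{Narzillaev} therefore does not occur on any of the sets $L_j$.

\begin{corollary}\label{cor:BM}
Let $L$ be a nonempty compact set given by Theorem~\ref{thm:measure}. For every $\psi\in C(L)$ and $t>0$, there is $C$ such that
\[
 \sup_L|p|e^{-k\psi}\le Ce^{tk}\left(\int_L|p|^2e^{-2k\psi}\,d\mu\right)^{1/2}
\]
for every $k\ge1$ and every polynomial $p$ of degree at most $k$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:measure}(i) gives $\mu(L)>0$. Since $\mu$ does not charge algebraic hypersurfaces, both sides are norms for each fixed $k$. If the assertion fails, there are therefore integers $k_1<k_2<\cdots$ and polynomials $p_j$ of degree at most $k_j$ such that $w_j=k_j^{-1}\log|p_j|\in\calL_1$ satisfies
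\[
 \sup_L(w_j-\psi)=0,\qquad
 \mu(L\cap\{w_j>\psi-t/2\})\le e^{-tk_j}.
\]
As $L$ is non-pluripolar, we may pass to a subsequence that converges in $L^1_{\mathrm{loc}}$ to a plurisubharmonic function $w$. Then $w=\limsup_jw_j$ q.e. The Borel--Cantelli lemma gives $w\le\psi-t/2$ almost everywhere on $L$. By Theorem~\ref{thm:measure}(i), this inequality holds everywhere on $L$, contrary to \eqref{eq:hartogs}.
\end{proof}

\section{H\"older regular subsets}\label{sec:holder}

We now prove Theorem~\ref{thm:holder}. With a H\"older continuous subsolution, the potentials in Proposition~\ref{prop:obstacle} satisfy uniform H\"older estimates. We can then treat all accuracies $t_k$ at once and take the closure of the resulting Borel set. In this section $\Omega=B(0,R)$ and $\rho=\norm z^2-R^2$.

H\"older continuity of each individual solution in the next lemma is Nguyen's theorem \cite{Nguyen20}. We need constants that do not depend on the measure, so we give a proof. It follows the method of \cite{GKZ,Nguyen20}.

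\begin{lemma}\label{lem:uniform}
Let $\nu$ be admissible, with a subsolution that is H\"older continuous of exponent $\beta\in(0,1]$. There are $C>0$ and $\gamma=\gamma(n,\beta)\in(0,1)$ such that
\[
 |U[\sigma](z)-U[\sigma](z')|\le CM^{1/n}\norm{z-z'}^\gamma
 \qquad(z,z'\in\Omega)
\]
for every $M>0$ and every measure $\sigma\le M\nu$.
\end{lemma}

\begin{proof}
By homogeneity, we may assume that $M=1$. All constants below are independent of $\sigma$. Put $\tau=\beta/(4n)$. Taking $s=\Capa(E)^{1/(4n)}$ in \eqref{eq:capacity} gives
\begin{equation}\label{eq:power}
 \nu(E)\le C\Capa(E)^{1+\tau}
\end{equation}
for sets of small capacity. Since $\nu$ is finite, the estimate holds for all Borel sets.

Extend $u=U[\sigma]$ by $b\rho$ to $\C^n$, and let $d>0$ be small. By \eqref{eq:barrier}, there is $C_1$ such that $u_d-C_1d\le u$ within distance $d$ of $\partial\Omega$. Put
\[
 w=\max\{u,u_d-C_1d\},\qquad\varphi=(w-u)|_\Omega.
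\]
Then $w|_\Omega\in\calE_0$, and $\varphi$ has compact support in $\Omega$. Since $u$ is uniformly bounded near $\cl\Omega$, Fubini's theorem gives
\[
 \norm\varphi_{L^1(\Omega)}\le\int_\Omega(u_d-u)\le Cd.
\]
The functions $u$ and $w$, the subsolution, and its convolutions are uniformly bounded on a larger ball. Hence $|\ddc\varphi\wedge T_s|(\Omega)\le C$ by the Chern--Levine--Nirenberg inequality. Taking $s=d^{1/(4n)}$ in \eqref{eq:parts}, we obtain
\begin{equation}\label{eq:integral}
 \int\varphi\,d\nu\le Cd^\tau.
\end{equation}

Let $m(x)=\nu(\{\varphi>x\})$. By \eqref{eq:power} and \eqref{eq:sublevel},
\[
 m(x+y)\le C\bigl(y^{-n}m(x)\bigr)^{1+\tau}\qquad(x\ge0,\ y>0).
\]
Put $\kappa=\tau/(n(1+\tau))$. For a sufficiently large constant $C_2$, the inequality $m(x)\le m_0$ implies $m(x+C_2m_0^\kappa)\le m_0/2$. Iterating and summing a geometric series gives $m(x+Cm_0^\kappa)=0$. By \eqref{eq:integral}, we may start with $x=d^{\tau/2}$ and $m_0=Cd^{\tau/2}$. Thus $\varphi\le Cd^{2\gamma}$ almost everywhere for $\nu$, where $\gamma=\kappa\tau/4$. By \eqref{eq:domination}, the same bound holds everywhere. Consequently,
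\[
 0\le u_d-u\le Cd^{2\gamma}\quad\text{on }\Omega.
\]
Since $\norm{\nabla u_d}\le C/d$, we have $|u(z)-u(z')|\le Cd^{2\gamma}+C\norm{z-z'}/d$. For nearby points, take $d=\norm{z-z'}^{1/2}$. For the other pairs, use \eqref{eq:barrier}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Choose a compact set $K\subset E$ with $\mu(E\setminus K)<\eps/2$ on which the density of $\mu$ with respect to $(\ddc v)^n$ is bounded. Put $\nu=\mu|_K$. Cover $K$ by finitely many balls $B(z_i,r_i/2)$ with $\cl B(z_i,r_i)\subset D$. For suitable constants $c_i$ and $b_i$, the function
\[
 \max\{v-c_i,\ b_i(\norm{z-z_i}^2-r_i^2)\}
\]
equals $v-c_i$ on $B(z_i,r_i/2)$ and extends from $B(z_i,r_i)$ to $\C^n$ by its second entry. A multiple of the sum of these functions is a subsolution for $\nu$. On bounded sets it is H\"older continuous with the exponent of $v$. Choose $R$ so that $K\subset B(0,R-2)$. Lemma~\ref{lem:uniform} then applies to $\nu$.

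\emph{An estimate for the envelope.}
Apply Proposition~\ref{prop:obstacle} with
\[
 t_k=2^{-k},\qquad M_k=N4^k\qquad(k\ge1),
\]
where $N\ge1$ and $2I(\rho)/N<\eps/2$. Let $A$ be the resulting set, and put $L=\cl A$. Then $L\subset K$ and $\mu(E\setminus L)<\eps$.

Fix $k$, and let $\sigma_\eta\le M_k\nu$ satisfy \eqref{eq:obstacle}. For $a\in A$ and $z\in\Omega$, \eqref{eq:Q}, Lemma~\ref{lem:uniform}, and \eqref{eq:split} give
\begin{align*}
 Q_L(z)\le Q_A(z)
 &\le U[\sigma_\eta|_A](a)+C4^k\norm{z-a}^\gamma\\
 &\le\rho(a)+2^{-k}-U[\sigma_\eta|_{\Omega\setminus A}](a)+C4^k\norm{z-a}^\gamma.
\end{align*}
As $\eta\to0$, the functions $U[\sigma_\eta|_{\Omega\setminus A}]$ tend to zero in $L^1$ by \eqref{eq:L1}. They are equicontinuous by Lemma~\ref{lem:uniform}, so they tend to zero at $a$. Since $\rho$ is Lipschitz on $\Omega$, we conclude that
\[
 Q_L(z)-\rho(z)\le2^{-k}+C4^k\norm{z-a}^\gamma\qquad(k\ge1),
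\]
with $C$ independent of $k$, $a$, and $z$. The right side is continuous in $a$, so the estimate holds for all $a\in L$. For $z\ne a$, choose $k$ so that $8^{-k}$ is comparable to $\norm{z-a}^\gamma$; for $z=a$, let $k\to\infty$. With $\alpha=\gamma/3$, this yields
\begin{equation}\label{eq:Q-holder}
 Q_L(z)-\rho(z)\le C\norm{z-a}^\alpha\qquad(a\in L,\ z\in\Omega).
\end{equation}
In particular, $L$ is locally pluriregular, by Lemma~\ref{lem:glue} and \eqref{eq:criterion}.

\emph{The local Green functions.}
Fix $a\in L$ and $0<r\le1$. Put
\[
 V=V^*_{L\cap\cl B(a,r)}\in\calL_1,\qquad m=\max\Bigl\{1,\sup_{B(a,r)}V\Bigr\}.
\]
Apply Lemma~\ref{lem:glue} to $w=V/m$. Since $V=0$ q.e. on $L\cap B(a,r)$, the resulting function $W$ is a competitor for $Q_L$. By \eqref{eq:Q-holder}, there is $C_3\ge1$, independent of $a$ and $r$, such that
\begin{equation}\label{eq:with-m}
 V(z)\le C_3\,m\,r^{-2}\norm{z-a}^\alpha\qquad(z\in B(a,r)).
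\end{equation}
It remains to bound $m$. Put $s=(r^2/(2C_3))^{1/\alpha}<r$. Then $V\le m/2$ on $\cl B(a,s)$. Comparison with the extremal function of this ball gives
\[
 V(z)\le\frac m2+\log^+\frac{\norm{z-a}}s\qquad(z\in\C^n).
\]
Hence $m\le\max\{1,2\log(r/s)\}\le C/r$, and \eqref{eq:with-m} gives \eqref{eq:local-holder} on $B(a,r)$. For $\norm{z-a}\ge r$,
\[
 V(z)\le m+\log\frac{\norm{z-a}}r
 \le\Bigl(\frac Cr+\frac1\alpha\Bigr)\Bigl(\frac{\norm{z-a}}r\Bigr)^\alpha.
\]
This proves \eqref{eq:local-holder} at the remaining points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:markov}]
The equivalence of (i) and (ii) follows from the theorem of \cite{BCP} quoted in the introduction. If (i) holds, then $(\ddc V_L)^n$ is a nonzero measure supported on $L$, which gives (iii).

Assume (iii). Choose a compact set $K\subset E\cap D$ such that $\mu=(\ddc v)^n|_K$ is nonzero. Apply Theorem~\ref{thm:holder} to $\mu$ and $K$ with $\eps<\mu(K)$. The resulting set $L$ is nonempty, and \eqref{eq:local-holder} with $r=1$ gives
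\[
 V_L(z)\le C\dist(z,L)^\alpha.
\]
We conclude by B\l ocki's translation argument. If $u$ is a competitor for $V_L$ and $h\in\C^n$, then $u(\cdot+h)-C\norm h^\alpha$ is also a competitor. Hence $|V_L(z+h)-V_L(z)|\le C\norm h^\alpha$, which is (i).

Finally, suppose that $E$ has Hausdorff dimension greater than $2n-2$. By Frostman's lemma, a compact subset of $E$ carries a probability measure $\mu$ with $\mu(B(z,r))\le Cr^{2n-2+s}$ for some $s>0$ and all balls $B(z,r)$. By the theorem of Hiep \cite{Hiep}, a measure with this growth on a compact K\"ahler manifold is, after normalization, the Monge--Amp\`ere measure of a H\"older continuous quasi-plurisubharmonic function. Applying this on projective space and passing to a potential on a large ball in $\C^n$ gives (iii).
\end{proof}

\end{document}
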